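\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\vect}{{\mathrm{vect}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\begin{document}

\title{Nonstable $K$-theory for simple regular rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every countable simple Riesz group is the ordered
$K_0$-group of a simple unit-regular algebra over any prescribed
countable field. No unperforation hypothesis is imposed, and torsion
is allowed. This determines the range of $K_0$ on countable simple
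unit-regular rings, and it solves the Realization Problem for von
Neumann regular rings for all simple separative monoids. More
generally, we realize every sequential direct limit, with order-unit,
of finite direct sums of countable simple Riesz groups.
\end{abstract}
\maketitle

\section{Introduction}

For a von Neumann regular ring $R$, the monoid $V(R)$ of isomorphism
classes of finitely generated projective modules is conical and has
refinement. Goodearl \cite{Gdirect} asked which monoids arise in this
way. Wehrung \cite{Wnon} found further obstructions in cardinality
$\aleph_2$, and the \emph{Realization Problem} \cite{Asurvey} asks
whether every countable conical refinement monoid is of the form
$V(R)$.

The positive cones of countable dimension groups are realized by
ultramatricial algebras \cite{Elliott}, \cite{EHS}, and countable
abelian groups with a zero adjoined are realized by purely infinite
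simple regular rings \cite{AGP}. Ara, Moreno and Pardo \cite{AMP}
computed the monoid of a graph algebra and showed that it is a
separative, unperforated refinement monoid. Their work led to the
realization of all graph monoids \cite{AB}, of all finitely generated
conical refinement monoids \cite{ABP}, and recently of all countable
super adaptable monoids \cite{ABCPV}. All these monoids are
\emph{tame}, that is, direct limits of finitely generated refinement
monoids, and so they are unperforated. Some wild monoids are realized
in \cite{AG}. The closest precedent for our work is due to Goodearl
\cite{Gtorsion}, who embedded every countable torsion group in $K_0$
of a simple unit-regular algebra over a countable field. In his
examples $K_0$ is strictly unperforated: $nx>0$ implies $x>0$. It is
pointed out in \cite[Chapter 1]{ABCPV} that the lack of properties
such as unperforation puts most wild monoids beyond the available
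techniques.

Recall that a \emph{Riesz group} is a directed partially ordered
abelian group whose positive cone has refinement. The group $K_0(R)$
of a unit-regular ring $R$ is a Riesz group, and it is simple if $R$
is simple. Simple Riesz groups can be badly perforated \cite{Wemb},
\cite{Pardo}. Our goal is to show that, nevertheless, all the
countable ones occur.

\medskip
\noindent\textbf{Main Theorem.} \emph{Let $K$ be a countable field and
let $(G,u)$ be a countable simple Riesz group with order-unit. Then
there is a countable simple unit-regular $K$-algebra $R$ such that
$(K_0(R),K_0(R)^+,[R])\cong(G,G^+,u)$.}
\medskip

We prove a more general statement (Theorem \ref{main}), on direct
limits of finite direct sums of simple Riesz groups. Over a countable
field, Elliott's realization of dimension groups corresponds to the
case where all the summands are $\Z$. Together with \cite{AGP}, the
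Main Theorem shows that every countable simple separative conical
refinement monoid is realized by a regular ring (Corollary
\ref{separative}). It also gives simple unit-regular algebras whose
rank functions do not determine the order on projective modules
(Corollary \ref{perforated}). We do not solve the Realization Problem
in full: we treat neither arbitrary non-simple Riesz groups nor
non-separative monoids, and the countability of $K$ is used throughout.

The ring is built by splitting exact sequences freely, over and over
again. Each round creates new kernels and cokernels, to which we must
assign values in $G^+$. Three facts make this possible. First, a
fixed-point argument shows that a round forces no new inequalities
between the old classes. Second, a finite system of strict linear
inequalities over a simple Riesz group other than $\Z$ can be solved as
soon as it has no false formal consequence. Third, there are enough
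finite-dimensional representations to reduce the infinitely many
inequalities that a new class has to satisfy to finitely many.

The free construction is modelled on Bergman's universal constructions
\cite{Bergman}, and we analyze it by a linear analogue of Stallings'
core graphs \cite{Stallings}. Bound modules come from Cohn's theory of
firs \cite{Cohn}, and the fixed-point argument is an instance of
Tarski's \cite{Tarski}. That free constructions of regular rings have
many finite-dimensional representations goes back to Goodearl, Menal
and Moncasi \cite{GMM}.

The paper is organized as follows. Section 2 fixes the terminology, and
Section 3 deals with linear inequalities. In Section 4 we adjoin
complements to an abelian category and describe the resulting finitely
presented modules. From these we obtain in Section 5 a new abelian
category, and we compute the order that it induces on the old classes.
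Its finite-dimensional representations are studied in Section 6. The
realization theorem is proved in Section 7.

\section{Basic concepts}

Our references are \cite{vnrr} for regular rings and \cite{poag} for
ordered groups. In a partially ordered abelian group $G$, we write
$x>0$ if $x\in G^+\setminus\{0\}$. Refinement in $G^+$ is equivalent to
\emph{interpolation}: given finitely many elements $a_i\le b_j$, there
is $z$ with $a_i\le z\le b_j$ for all $i,j$. A nonzero Riesz group is
\emph{simple} if every $x>0$ is an order-unit. A regular ring $R$ is
unit-regular if and only if $V(R)$ is cancellative
\cite[Theorem 4.5]{vnrr}, and then $V(R)=K_0(R)^+$.

We fix a countable (possibly finite) field $K$. All categories and
functors are $K$-linear, and $\vect$ is the category of
finite-dimensional vector spaces. A category is \emph{countable} if, up
to equivalence, it has countably many objects and morphisms. For an
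abelian category $\cA$, we denote by $K_0(\cA)$ its Grothendieck group
with respect to short exact sequences, and by $K_0(\cA)^+$ the set of
classes of objects. A \emph{representation} of $\cA$ is an exact
functor $V\colon\cA^{\mathrm{op}}\to\vect$. It gives a homomorphism
\[
d_V\colon K_0(\cA)\to\Z,\qquad d_V[Z]=\dim V(Z).
\]

\begin{definition}
A countable abelian category $\cA$ is \emph{residually finite} if:
\begin{enumerate}
\item[(R1)] for each object $Z\ne0$ there is a representation $V$ with
$V(Z)\ne0$;
\item[(R2)] an element of $K_0(\cA)$ killed by every $d_V$ is a torsion
element;
\item[(R3)] $K_0(\cA)$ is the direct sum of a finite group and a free
abelian group.
\end{enumerate}
\end{definition}

The category $\vect$ is residually finite, and so is a finite product
of residually finite categories.

We will use the following standard consequences of the lemmas of
Gordan and Dickson. Let $H$ be a finitely generated abelian group. A
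submonoid of $H$ defined by finitely many inequalities $d(x)\ge0$, with
$d\in\Hom(H,\Z)$, is finitely generated. So is the intersection of a
finitely generated submonoid with a subgroup. Finally, if $C_0\subseteq
C$ are finitely generated submonoids and every element of $C$ has a
positive multiple in $C_0$, then $C$ is a finite union of translates of
$C_0$, and every monoid between $C_0$ and $C$ is finitely generated.

\section{Linear inequalities in simple Riesz groups}

In this section $G$ is a simple Riesz group which is not isomorphic to
$(\Z,\Z^+)$.

\begin{lemma}\label{small}
Let $n\ge1$.
\begin{enumerate}
\item[(a)] Given $x_1,\dots,x_r>0$, there is $\varepsilon>0$ with
$n\varepsilon<x_i$ for all $i$.
\item[(b)] Given finitely many elements $a_i<b_j$, there is $z$ with
$a_i<z<b_j$ for all $i,j$.
\item[(c)] If $l\ge0$, $0\le z\le nl$ and $\varepsilon>0$, there is $x$
with $0\le x\le l$ and $z-\varepsilon\le nx\le z$.
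\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $x,y>0$, then $x$ lies below a multiple of $y$, so it is a sum of
elements of $[0,y]$. Hence $x$ and $y$ have a common lower bound $>0$.
It also follows that no $y>0$ is minimal, for otherwise $G^+=\Z^+y$.
So each $x>0$ is a sum of two elements $>0$, and $2\varepsilon\le x$
for some $\varepsilon>0$. Now iterate.

(b) Take $\varepsilon>0$ with $2\varepsilon<b_j-a_i$ for all $i,j$, and
interpolate between the $a_i+\varepsilon$ and the $b_j-\varepsilon$.
If one of the families is empty, use that $G$ is directed.

(c) We use a known decomposition (cf.\ \cite[Lemma 1.9]{Winj}): one can
write
\begin{equation}\label{layers}
l=c_0+\dots+c_n,\qquad z=\sum_i ic_i,\qquad c_i\ge0 .
\end{equation}
Indeed, write $z=z'+y$ with $0\le z'\le(n-1)l$ and $0\le y\le l$,
decompose $z'$ by induction, write $y=\sum y_i$ with $0\le y_i\le c_i$,
and move $y_i$ from $c_i$ to $c_{i+1}$.

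Take $\delta>0$ with $n^3\delta<\varepsilon$. Each $c_i$ lies below a
multiple of $\delta$, so \eqref{layers} gives $c_i=\sum_j je_{ij}$ with
$e_{ij}\ge0$ and $\sum_je_{ij}=\delta$. Dividing each $j$ by $n$, we get
$c_i=nq_i+r_i$ with $q_i\ge0$ and $0\le r_i\le n\delta$. The element
$x=\sum_{i=1}^niq_i$ is as required.
\end{proof}

A \emph{system} is a finite set $\Sigma\subseteq G\times\Z$, and $x\in G$
is a \emph{solution} if $c+mx>0$ for all $(c,m)\in\Sigma$. We call $m$
the \emph{coefficient} of $(c,m)$. A nonempty finite family of members
of $\Sigma$, with repetitions allowed, is \emph{cancelling} if its sum
has the form $(c,0)$. We say that $\Sigma$ is \emph{consistent} if $c>0$
for every such sum. It suffices to check this on the minimal cancelling
families.

We need an observation of Lambert \cite{Lambert}: if all the
coefficients are $\ge-\ell$, where $\ell\ge1$, then a minimal cancelling
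family has at most $\ell$ terms with positive coefficient. To see this,
we may assume that no coefficient is zero, and order the family so that
a coefficient is positive exactly when the sum of the preceding ones is
$\le0$. The partial sums preceding the positive terms lie in
$(-\ell,0]$, and they are distinct by minimality. In particular there
are only finitely many minimal cancelling families.

\begin{proposition}\label{onevariable}
Every consistent system has a solution.
\end{proposition}

\begin{proof}
We use induction on a bound $n$ for the absolute values of the
coefficients. The case $n=1$ is Lemma \ref{small}(b). Let $n\ge2$.

Suppose first that the coefficient $-n$ does not occur. Let
$(c,n)\in\Sigma$. For $y\in G$, let $\Sigma(y)$ be obtained by replacing
$(c,n)$ with the two members $(c+y,n-1)$ and $(-y,1)$. A solution of
$\Sigma(y)$ is a solution of $\Sigma$. Consider a minimal cancelling
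family in $\Sigma(y)$ which uses the new members $p$ and $q$ times
respectively. Its sum is $(c'+(p-q)y,0)$ with $c'$ independent of $y$,
and $p+q\le n-1$ by Lambert's bound. The pairs $(c',p-q)$ form a system
$\Sigma'$ in the unknown $y$. A cancelling family in $\Sigma'$ uses the
two new members equally often in total, so its sum is the sum of a
cancelling family in $\Sigma$. Thus $\Sigma'$ is consistent, and it has
a solution $y$ by induction. For this $y$ the system $\Sigma(y)$ is
consistent. Repeating the process, we remove all members with
coefficient $n$, and then the induction hypothesis gives a solution. The
case where the coefficient $n$ does not occur is symmetric.

In general, write $\Sigma=\Sigma_0\sqcup\Sigma_+\sqcup\Sigma_-$, where
$\Sigma_\pm$ consists of the members with coefficient $\pm n$. Consider
the families in $\Sigma_0\cup\Sigma_+$ which become minimal cancelling
after adjoining $q\ge1$ terms with coefficient $1$, and let $\Sigma_1$
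be the finite set of their sums $(c,-q)$. Here $q\le n-1$. The system
$\Sigma_0\cup\Sigma_1\cup\Sigma_-$ is consistent, because its members
are sums of members of $\Sigma$. By the previous paragraph it has a
solution $x_-$. Since $x_-$ solves $\Sigma_1$, the system
$\Sigma_0\cup\Sigma_+\cup\{(-x_-,1)\}$ is consistent, and so it has a
solution $x_+$. Then $x_-<x_+$, and every $x\in[x_-,x_+]$ solves
$\Sigma_0$.

Each of the elements $nx_-$ and $-c$, for $(c,n)\in\Sigma_+$, is strictly
smaller than each of the elements $nx_+$ and $c'$, for
$(c',-n)\in\Sigma_-$. Take $z$ strictly between these two sets, and
$\varepsilon>0$ with $-c<z-\varepsilon$ for all $(c,n)\in\Sigma_+$.
Lemma \ref{small}(c), applied to $z-nx_-\le n(x_+-x_-)$, gives
$x\in[x_-,x_+]$ with $z-\varepsilon\le nx\le z$. This $x$ solves
$\Sigma$.
\end{proof}

\begin{theorem}\label{extension}
Let $H\subseteq H'$ be finitely generated abelian groups with $H'/H$
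free, and let $M$ be a finitely generated submonoid of $H'$ with
$M\cap(-M)=0$. If $h\colon H\to G$ is a homomorphism with $h(x)>0$ for
all nonzero $x\in M\cap H$, then $h$ extends to $h'\colon H'\to G$ with
$h'(x)>0$ for all nonzero $x\in M$.
\end{theorem}

\begin{proof}
The intersection of $M$ with a subgroup is finitely generated, so by
induction we can assume that $H'=H\oplus\Z t$. Let $a_i+m_it$ be nonzero
generators of $M$. The system $\{(h(a_i),m_i)\}$ is consistent, and we
let $h'(t)$ be a solution.
\end{proof}

\section{Adjoining complements}

In Sections 4--6 we fix a countable abelian category $\cA$ and, possibly,
a pair $(X,Y)$ of nonzero objects, called the \emph{gluing pair}. Put
$\omega=[X]-[Y]$, or $\omega=0$ if there is no gluing pair, and
\[
\Gamma=K_0(\cA)/\Z\omega .
\]
We want to split all exact sequences, and to make $X$ isomorphic to $Y$
by giving them a common complement in $X\oplus Y$.

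A \emph{frame} $\sigma$ consists of an object $P=P_\sigma$ and one or two
\emph{marked} subobjects. There is one frame for each pair $I\subset P$
with $0\ne I\ne P$, in which $I$ is marked. If there is a gluing pair,
there is one more frame, with $P=X\oplus Y$ and both $X$ and $Y$ marked.
For a marked $I$ we write $i\colon I\to P$ and $\pi\colon P\to P/I$ for
the canonical maps. The class $\nu_\sigma=[P/I]\in\Gamma$ depends only on
$\sigma$.

A \emph{module} is an exact functor $V$ from $\cA^{\mathrm{op}}$ to
vector spaces, together with subspaces $W_\sigma(V)\subseteq
V(P_\sigma)$ such that $i^*\colon W_\sigma(V)\to V(I)$ is bijective for
each marked $I$. Homomorphisms are the natural transformations
preserving these subspaces. A module carries operators
\[
\rho\colon V(I)\to V(P),\qquad \tau\colon V(P)\to V(P/I),
\]
determined by $i^*\rho=1$, $\tau\pi^*=1$ and
$\operatorname{im}\rho=\ker\tau=W_\sigma(V)$.

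Modules are the same as right modules over the countable additive
category $\cP$ obtained from $\cA$ by adjoining, for each frame and
marked $I$, morphisms $r_I\colon P\to I$ and $t_I\colon P/I\to P$ with
$r_Ii=1$, $\pi t_I=1$ and $ir_I+t_I\pi=1$, and with $r_Xt_Y=0=r_Yt_X$ in
the gluing frame. In particular they form an abelian category in which
exactness is pointwise. The modules $FZ=\Hom_\cP(-,Z)$, for $Z\in\cA$,
are projective generators, and $\Hom(FZ,V)=V(Z)$. Let $\cM$ be the
category of finitely presented modules.

\begin{definition}
A \emph{core} $c=(Z,W)$ consists of an object $Z\in\cA$ and subspaces
$W_\sigma\subseteq\Hom_\cA(P_\sigma,Z)$ such that
$|c|:=\sum_\sigma\dim W_\sigma$ is finite and the restriction
$W_\sigma\to\Hom_\cA(I,Z)$ is injective for each marked $I$.
\end{definition}

A morphism of cores is a morphism in $\cA$ preserving the subspaces. A
morphism from $c$ to a module $V$ is an element $v\in V(Z)$ such that
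$w^*v\in W_\sigma(V)$ for all $\sigma$ and all $w\in W_\sigma$.

Suppose that $I$ is marked in $\sigma$ and that $y\colon I\to Z$ is not
the restriction of an element of $W_\sigma$. Let $Z^+$ be the pushout of
$y$ and $i$, with its map $w^+\colon P\to Z^+$. There is an exact
sequence
\[
0\longrightarrow Z\longrightarrow Z^+\overset{f}{\longrightarrow}P/I
\longrightarrow0,\qquad fw^+=\pi .
\]
Adding $w^+$ to $W_\sigma$ gives a core $c^+$, which we call the
\emph{expansion} of $c$ at $y$. (If there is a second marked subobject
$I'$, restriction to $I'$ stays injective because $\pi|_{I'}\ne0$.) Since
$V(Z^+)=V(Z)\times_{V(I)}V(P)$, every morphism from $c$ to a module $V$
extends uniquely to $c^+$.

By countability, there is a sequence of expansions $c=c_0,c_1,\dots$,
with $c_n=(Z_n,W_n)$, such that for each frame every $y\colon I\to Z_n$
eventually becomes the restriction of an element of $W_{m,\sigma}$. The
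union $\hat c$ of the functors $\Hom_\cA(-,Z_n)$, with the subspaces
$\bigcup_nW_{n,\sigma}$, is then a module, and
\[
\Hom(\hat c,V)=\Hom(c,V).
\]
So $\hat c$ is finitely presented and independent of the choices. We call
it the \emph{completion} of $c$. It contains $\Hom_\cA(-,Z)$, and the
completion of $(Z,0)$ is $FZ$. A morphism from a core to $\hat c$ comes
from a morphism to some $c_n$.

A subobject $Z'\subseteq Z$ is \emph{closed} in $c$ if $w(I)\subseteq Z'$
implies $w(P)\subseteq Z'$, for all $w\in W_\sigma$ and all marked $I$.
In that case put $W'_\sigma=W_\sigma\cap\Hom(P_\sigma,Z')$. Both
$c'=(Z',W')$ and $c/c'=(Z/Z',W/W')$ are cores.

\begin{lemma}\label{closed}
If $c'$ is closed in $c$, then
$0\to\hat{c}'\to\hat c\to\widehat{c/c'}\to0$ is exact. Every finitely
generated submodule of $\hat c$ has the form $\hat c'$, with $c'$ closed
in some $c_n$.
\end{lemma}

\begin{proof}
Right exactness follows from the universal property. Since $c'$ is
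closed, a map $y$ at which $c'$ can be expanded is also one at which $c$
can be expanded. The first expansion is closed in the second, as the
quotient has not changed. So $\hat c'$ is the union of a chain of cores
contained in iterated expansions of $c$, and it embeds in $\hat c$.

A finitely generated submodule $U$ of $\hat c$ is generated by a
morphism from an object of $\cA$ to some $Z_n$. Let $Z'$ be its image.
The inclusion $Z'\to Z_n$, viewed in $\hat c(Z')$, vanishes in
$\hat c/U$. If $w\in W_{n,\sigma}$ and $w(I)\subseteq Z'$, then $i^*w$
vanishes in the module $\hat c/U$, and hence so does $w$. We may then
replace $Z'$ by $Z'+w(P)$. After at most $|c_n|$ proper enlargements $Z'$
is closed, and $U=\hat c'$.
\end{proof}

It follows that every finitely presented module is the completion of a
core, and that its finitely generated submodules are finitely presented.
Thus $\cM$ is abelian. From now on, submodules of objects of $\cM$ are
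understood to be finitely generated.

\begin{lemma}\label{peel}
Let $\varphi\colon c'=(Z',W')\to c^+$ be a morphism to an expansion, and
put $g=f\varphi\colon Z'\to P/I$. Then either $gw=0$ for all the elements
$w$ of all the spaces $W'_\sigma$, or $c'$ is an expansion of the core
$(\ker g,\{w\in W'\mid gw=0\})$.
\end{lemma}

\begin{proof}
Each $gw$ is a scalar multiple of $\pi$ in the frame of the expansion,
and is zero in the other frames. If $gw=\pi$, then $w$ maps $I$ into
$\ker g$ and induces an isomorphism $P/I\to Z'/\ker g$. So $Z'$ is the
pushout of $w|_I$ and $i$.
\end{proof}

We call $T\in\cM$ \emph{bound} if $\Hom(T,FZ)=0$ for all $Z$. Quotients
and finite direct sums of bound modules are bound.

\begin{proposition}\label{structure}\mbox{}
\begin{enumerate}
\item[(a)] Every submodule of $FZ$ is isomorphic to some $FZ'$.
\item[(b)] There is a function $\chi$ from the objects of $\cM$ to
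$\Gamma$, additive on short exact sequences, with $\chi(FZ)=[Z]$.
\item[(c)] Every $N\in\cM$ has a largest bound submodule $bN$, and
$N\cong bN\oplus FZ$ for some $Z$.
\item[(d)] If $T$ is bound and $N\in\cM$, then $\Hom(T,N)$ is
finite-dimensional. The bound submodules of $T$ satisfy the descending
chain condition.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The submodule is $\hat c'$, with $c'=(Z',W')$ closed in an $n$-fold
expansion $c_n$ of $(Z,0)$. If $n=0$ it is $FZ'$. Otherwise apply Lemma
\ref{peel} to $c'\to c_n$. The object $\ker g=Z'\cap Z_{n-1}$ defines a
closed core $c''$ in $c_{n-1}$. Either $c'$ is an expansion of $c''$, or
$c''$ is closed in $c'$ with quotient $(g(Z'),0)$. So $\hat c'$ is
isomorphic to $\hat c''$ or to $\hat c''\oplus F(g(Z'))$, and we conclude
by induction.

(b) Put $\chi(c)=[Z]-\sum_\sigma(\dim W_\sigma)\nu_\sigma$. This is
invariant under expansion, and $\chi(c)=\chi(c')+\chi(c/c')$ if $c'$ is
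closed in $c$. By Lemma \ref{closed}, it is enough to show that
$\chi(c')=\chi(c)$ whenever $\hat c'=\hat c$. After expanding $c$, we can
assume that $c'=(Z',W')$ is contained in $c=(Z,W)$. Suppose that
$w\in W_\sigma\setminus W'_\sigma$ and $w(I)\subseteq Z'$. Then we can
expand $c'$ at $w|_I$. The expansion embeds in the common completion,
with its new element going to $w$, so it is still contained in $c$. After
finitely many steps $c'$ is closed in $c$. The completion of $c/c'$ is
then zero, so $c'=c$.

(c) and (d). Write $N=\hat c$ with $c=(Z,W)$ and $|c|$ minimal. Let $Z^0$
be the sum of the images of the elements of the spaces $W_\sigma$. It
defines a closed core $c^0=(Z^0,W)$, and $N\cong\hat c^0\oplus F(Z/Z^0)$
by Lemma \ref{closed}. By minimality $c^0$ is not an expansion of any
core. Consider a morphism from $c^0$ to an expansion $e^+$ of a core $e$.
The map $g$ of Lemma \ref{peel} kills all of $W$, so $g=0$ and the
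morphism takes values in $e$. Hence
\[
\Hom(\hat c^0,\hat e)=\Hom(c^0,e)
\]
for every core $e$. A morphism $c^0\to e$ is determined by its effect on
$W$, so this space has dimension at most $|c^0|\,|e|$. Taking $e=(Z',0)$
we see that $\hat c^0$ is bound, which proves (c) and the first part of
(d). Finally, choose such cores for bound modules $T'\subseteq T$. The
inclusion comes from an injective morphism of these cores, which is an
isomorphism if it is onto on the spaces $W_\sigma$. So $|c^0|$ drops
strictly when we pass to a proper bound submodule.
\end{proof}

\section{The order on the Grothendieck group}

Consider the finitely presented covariant functors from $\cM$ to vector
spaces. They form an abelian category, in which exactness is pointwise and
the projectives are the representable functors \cite{Auscoh}. Each such
functor $\Phi$ has a resolution
\begin{equation}\label{resolution}
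0\to\Hom(N_2,-)\to\Hom(N_1,-)\to\Hom(N_0,-)\to\Phi\to0,
\end{equation}
induced by an exact sequence
$N_0\overset{f}{\to}N_1\overset{p}{\to}N_2\to0$ in $\cM$. Let $\cA'$ be
the \emph{opposite} of this category. It is a countable abelian category,
and there is an additive functor
\[
\cA\longrightarrow\cA',\qquad Z\longmapsto\Hom(FZ,-).
\]
This functor sends short exact sequences to split exact sequences, and it
sends $X$ and $Y$ to isomorphic objects.

By \eqref{resolution}, $K_0(\cA')$ is the Grothendieck group of $\cM$ with
respect to direct sums. Let $D$ be the corresponding group for the bound
modules. They have finite-dimensional endomorphism rings, so the
Krull--Schmidt theorem holds for them and $D$ is free. By Proposition
\ref{structure} we can identify
\begin{equation}\label{K0}
K_0(\cA')=\Gamma\oplus D,
\end{equation}
the class of $\Hom(N,-)$ being $(\chi(N/bN),[bN])$.

\begin{theorem}\label{conservative}
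The set $K_0(\cA')^+\cap\Gamma$ is the image of $K_0(\cA)^+$ in $\Gamma$.
\end{theorem}

\begin{proof}
One inclusion is clear. Let $\Phi$ be as in \eqref{resolution}, with class
$x\in\Gamma$, and put $T_j=bN_j$. Then
$x=\sum_j(-1)^j\chi(N_j/T_j)$. Since the component of $[\Phi]$ in $D$ is
zero, there is an isomorphism $\theta\colon T_0\oplus T_2\to T_1$.

On pairs of bound submodules $U_0\subseteq T_0$, $U_2\subseteq T_2$,
consider the order-preserving map
\[
(U_0,U_2)\longmapsto\bigl(b(f^{-1}(U_1)),\,p(U_1)\bigr),
\qquad\text{where }U_1=\theta(U_0\oplus U_2).
\]
Its iterates on $(T_0,T_2)$ form a descending chain, so by Proposition
\ref{structure}(d) it has a fixed point $(U_0,U_2)$. For this pair we have
an exact sequence
\[
0\to f^{-1}(U_1)/U_0\to N_0/U_0\to N_1/U_1\to N_2/U_2\to0 .
\]
Its first term is isomorphic to some $FZ$, by Proposition
\ref{structure}(c). Moreover $\theta$ induces an isomorphism
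$T_0/U_0\oplus T_2/U_2\cong T_1/U_1$. Therefore
\[
[Z]=\sum_j(-1)^j\chi(N_j/U_j)=x+\sum_j(-1)^j\chi(T_j/U_j)=x .\qedhere
\]
\end{proof}

\section{Finite-dimensional representations}

In this section we assume that $\cA$ is residually finite and that the
following condition holds:
\begin{enumerate}
\item[(B)] as $V$ runs over the representations of $\cA$, the number
$d_V(\omega)$ is either always zero or takes both signs.
\end{enumerate}
We will show that $\cA'$ is residually finite.

Call a representation $V$ \emph{balanced} if $d_V(\omega)=0$. By (B), every
representation is a direct summand of a balanced one. Two subspaces of the
same dimension in a finite-dimensional space have a common complement, so
every balanced representation can be made into a module. The modules so
obtained will be called \emph{finite}. A finite module $V$ gives a
representation of $\cA'$ extending the one of $\cA$, namely
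\[
\Phi\longmapsto\Phi(V):=\operatorname{coker}\bigl(\Hom(N_1,V)\to
\Hom(N_0,V)\bigr).
\]
This is well defined and exact because $V$ is a filtered colimit of objects
of $\cM$.

By an \emph{operator} on a module $E$ we mean a linear map $E(Z)\to E(Z')$
induced by a morphism of $\cP$. A \emph{configuration} in $E$ consists of
finitely many vectors $x_a\in E(Z_a)$, finitely many linear forms
$\xi_b\in E(Z'_b)^*$, and finitely many valid equations of the forms
\[
\sum_a\alpha_ax_a=0,\qquad\sum_b\xi_b\beta_b=0,\qquad
\xi_b(\gamma x_a)=\lambda,
\]
where $\alpha_a,\beta_b,\gamma$ are operators and $\lambda\in K$.

\begin{lemma}\label{transfer}
For each configuration in a module $E$, there is a finite module containing
vectors and linear forms which satisfy the same equations.
\end{lemma}

\begin{proof}
Write $W=W_\sigma(E)$. The operators $\rho$ and $\tau$ are characterized as
follows:
\begin{align*}
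x'=\rho x&\iff x'\in W,\ i^*x'=x; &
\xi'=\xi\rho&\iff\xi-\xi'i^*\in W^\perp;\\
x'=\tau x&\iff x-\pi^*x'\in W; &
\xi'=\xi\tau&\iff\xi'\in W^\perp,\ \xi'\pi^*=\xi .
\end{align*}
After adding vectors and forms, we can therefore assume that the equations
only involve morphisms of $\cA$, at the cost of requiring some vectors to
lie in $W_\sigma$ and some forms to lie in $W_\sigma^\perp$. Let
$B_\sigma\subseteq W_\sigma(E)$ and $C_\sigma\subseteq W_\sigma(E)^\perp$ be
their spans. We enlarge the equations so that they record all the linear
relations among these vectors and among these forms, and the fact that
$C_\sigma$ kills $B_\sigma$. For each marked $I$, we also add forms on $E(I)$
dual to the image under $i^*$ of a basis of $B_\sigma$, and vectors in
$E(P/I)$ whose images under $\pi^*$ are dual to a basis of $C_\sigma$,
together with the equations which express these dualities.

We first solve the equations in a balanced representation of $\cA$. Assemble
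the vectors into one vector $x\in E(Z)$ and the forms into one form
$\xi\in E(Z')^*$. The equations read
\[
f^*x=0,\qquad \xi f'^*=0,\qquad \xi(g_j^*x)=\lambda_j,
\]
with $f\colon Z_1\to Z$, $f'\colon Z'\to Z'_1$ and finitely many
$g_j\colon Z'\to Z$. Put $Q=\operatorname{coker}f$ and $Q'=\ker f'$. For any
exact functor $V$, solutions of the first two equations are the same as
elements of $V(Q)$ and of $V(Q')^*$. Let $L\subseteq\Hom_\cA(Q',Q)$ be the
span of the maps $\bar g_j$ induced by the $g_j$. The solution in $E$ shows
that $\bar g_j\mapsto\lambda_j$ defines a linear form on $L$.

An exact functor kills a morphism only if it kills its image. By (R1) there
is thus a balanced representation $V_0$ such that $L$ embeds in
$\Hom_K(V_0(Q),V_0(Q'))$. Every linear form on the latter space has the shape
$u\mapsto\sum_{k=1}^n\psi_k(uv_k)$. So the equations can be solved in
$V=V_0^n$ for some $n$.

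It remains to choose the complements. Let $B\subseteq V(P)$ and
$C\subseteq V(P)^*$ correspond to $B_\sigma$ and $C_\sigma$, and let $S_I$ be
the kernel of $V(P)\to V(I)$. The equations that we added give
\[
B\subseteq C^\perp,\qquad B\cap S_I=0,\qquad C^\perp+S_I=V(P)
\]
for each marked $I$. The image of $S_I\cap C^\perp$ in $C^\perp/B$ has
dimension $\dim S_I-\dim C$, which does not depend on $I$ because $V$ is
balanced. Choose a common complement of these (one or two) images, and let
$W_\sigma(V)$ be its preimage in $C^\perp$. Then $B\subseteq
W_\sigma(V)\subseteq C^\perp$, and $W_\sigma(V)$ is a complement of each
$S_I$ in $V(P)$.
\end{proof}

\begin{lemma}\label{perturb}
Let $T,T_1,T_2$ be bound modules. There are finite modules $V,V'$ with the
same underlying representation of $\cA$ such that
\[
\dim\Hom(T_j,V)-\dim\Hom(T_j,V')=\dim\Hom(T_j,T)\qquad(j=1,2).
\]
\end{lemma}

\begin{proof}
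We first show that $T$, after adding a projective module, differs from a
projective module by a perturbation of finite rank. Let $(Z,W)$ be a core of
$T$. The canonical map $p\colon FZ\to T$ is onto, and its kernel $J$ is
projective by Proposition \ref{structure}(a). Define a natural transformation
$s\colon T\to FZ$ of functors on $\cA$ along the expansions which build $T$.
On $\Hom_\cA(-,Z)$ it is the canonical map. At an expansion at $y$, we extend
it by sending the new element $w^+$ to $\rho(s(y))$. Then $ps=1$, and $s$ maps
all the new elements into the spaces $W_\sigma(FZ)$.

Use $s$ to identify the functors underlying $FZ$ and the module $E=J\oplus T$.
For $w\in W_\sigma(T)$ put $z_\sigma(w)=\rho i^*s(w)-s(w)\in J(P_\sigma)$,
computed in $FZ$. This vanishes on the new elements. Extend $z_\sigma$ to
$E(P_\sigma)$ by zero on $J(P_\sigma)$ and on a complement of $W_\sigma(T)$ in
$T(P_\sigma)$. Then
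\[
W_\sigma(FZ)=(1+z_\sigma)W_\sigma(E),
\]
and $\sum_\sigma\operatorname{rank}z_\sigma<\infty$. Write
$z_\sigma=\sum_ax_{\sigma a}\,\xi_{\sigma a}(\cdot)$, where $x_{\sigma a}\in
J(P_\sigma)$ and $\xi_{\sigma a}$ kills $J(P_\sigma)$. From now on operators
are those of $E$. For all $\sigma,a,a'$ and marked $I$, we have
\begin{equation}\label{nil}
\xi_{\sigma a}(x_{\sigma a'})=0,\qquad
\xi_{\sigma a}(\rho i^*x_{\sigma a'})=0 .
\end{equation}

Now let $V$ be any module with vectors and forms satisfying \eqref{nil}, and
define $z_\sigma$ on $V$ by the same formula. Both $z_\sigma$ and
$i^*z_\sigma\rho$ have square zero. So the subspaces $(1+z_\sigma)W_\sigma(V)$
define a second module $V'$ on the same functor. Thus $E'=FZ$.

Fix $j$ and a core $(Z_j,W_j)$ of $T_j$. Let $w$ run over bases of the spaces
$W_{j,\sigma}$, and choose one marked subobject in each frame. For
$v\in V(Z_j)$ and a family of scalars $t=(t_{w,a})\in K^m$, put
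\[
\alpha v=(\tau w^*v)_w,\qquad \kappa v=(\xi_{\sigma a}(w^*v))_{w,a},\qquad
\beta t=\Bigl(\sum_at_{w,a}\tau x_{\sigma a}\Bigr)_w .
\]
Then $\Hom(T_j,V)=\ker\alpha$ and $\Hom(T_j,V')=\ker(\alpha-\beta\kappa)$. Put
\[
\Lambda(V)=\{(\kappa v,t)\mid\alpha v=\beta t\}\subseteq K^m\oplus K^m .
\]
The two kernels contain $\ker\alpha\cap\ker\kappa$, with quotients isomorphic
to $\{t\mid(t,0)\in\Lambda(V)\}$ and $\{t\mid(t,t)\in\Lambda(V)\}$
respectively. So, when they are finite-dimensional, the difference of their
dimensions depends only on $\Lambda(V)$. For $V=E$ the kernels are
$\Hom(T_j,T)$ and $0$.

It is therefore enough to find a finite $V$ satisfying \eqref{nil} with
$\Lambda(V)=\Lambda(E)$, for $j=1,2$. We show that this equality follows from
a configuration in $E$. For each element $(t',t)$ of a basis of $\Lambda(E)$,
choose $v$ with $\kappa v=t'$ and $\alpha v=\beta t$. These equations force
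$\Lambda(V)\supseteq\Lambda(E)$. For each element $(\mu',\mu)$ of a basis of
$\Lambda(E)^\perp$, the form $(v,t)\mapsto\mu'(\kappa v)+\mu(t)$ vanishes on
the kernel of $(v,t)\mapsto\alpha v-\beta t$. So there is a form $\eta$ with
$\eta\alpha=\mu'\kappa$ and $\eta\beta=-\mu$. These equations force
$\Lambda(V)\subseteq\Lambda(E)$. Now apply Lemma \ref{transfer}.
\end{proof}

\begin{theorem}\label{resfinite}
The category $\cA'$ is residually finite.
\end{theorem}

\begin{proof}
Property (R3) follows from \eqref{K0}.

For (R1), let $\Phi\ne0$ and take $E\in\cM$ with $\Phi(E)\ne0$. Projective
presentations of $N_0$ and $N_1$ give operators $\alpha,\beta,\gamma$ such that
$\Phi(V)=\ker\alpha/\beta(\ker\gamma)$ for every module $V$. In $E$ we can find
a vector $x$ and forms $\xi,\eta$ with
\[
\alpha x=0,\qquad\xi\beta=\eta\gamma,\qquad\xi(x)=1 .
\]
By Lemma \ref{transfer} the same is true in a finite module $V$, and then
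$\Phi(V)\ne0$.

For (R2), let $(x,[T_1]-[T_2])\in\Gamma\oplus D$ be killed by all the
representations of $\cA'$. By Lemma \ref{perturb},
$\dim\Hom(T_1,T)=\dim\Hom(T_2,T)$ for all bound $T$. We deduce that
$T_1\cong T_2$ by an argument of Auslander \cite{Aus}. Let $T$ be an
indecomposable bound module, and let $g\colon T''=(T_1\oplus T_2)^r\to T$ be a
map whose components span the radical maps $T_1\oplus T_2\to T$. With
$T'=b(\ker g)$, the sequence
\[
0\to\Hom(T_j,T')\to\Hom(T_j,T'')\to\Hom(T_j,T)
\]
is exact. The cokernel of its last map has dimension
$m_j\dim(\End(T)/\operatorname{rad}\End(T))$, where $m_j$ is the multiplicity
of $T$ in $T_j$. Hence $m_1=m_2$, as claimed.

So the element lies in $\Gamma$. Lift it to $x\in K_0(\cA)$, which is killed by
all the balanced representations. If every representation is balanced, then $x$
is torsion. Otherwise, by (B), taking balanced direct sums of copies of two
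representations shows that the ratio $d_V(x)/d_V(\omega)$ has the same value
$p/q$ for all unbalanced $V$. Then $qx-p\omega$ is torsion by (R2) for $\cA$. In
both cases $x$ is torsion in $\Gamma$.
\end{proof}

\section{The realization theorem}

Let $\cV$ be a finite set of representations of $\cA$. We say that
$x\in K_0(\cA)$ is \emph{$\cV$-positive} if the numbers $d_V(x)$, $V\in\cV$, are
nonnegative and not all zero. We say that $\cV$ \emph{separates} a subgroup $H$
if only the torsion elements of $H$ are killed by all these $d_V$.

\begin{definition}
Let $G$ be a simple Riesz group. An \emph{approximation} of $G$ is a triple
$(\cA,H,h)$, where $\cA$ is residually finite, $H$ is a finitely generated
subgroup of $K_0(\cA)$ with $K_0(\cA)/H$ torsion-free, and $h\colon H\to G$ is a
homomorphism such that:
\begin{enumerate}
\item[(A1)] $h(H\cap K_0(\cA)^+)\subseteq G^+$;
\item[(A2)] there is a finite set $\cV$ separating $H$ such that, for each
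$\cV$-positive $x\in H$, we have $nh(x)>0$ for some $n\ge1$.
\end{enumerate}
\end{definition}

Condition (A2) persists when $\cV$ is enlarged. The class of a nonzero object
$Z$ is not torsion, by (R1). So if $[Z]\in H$, then $[Z]$ is $\cV$-positive and
$h[Z]>0$.

For each $g>0$, the triple $(\vect,\Z,1\mapsto g)$ is an approximation. The
\emph{product} $(\prod\cA_k,\bigoplus H_k,\sum h_k)$ of finitely many
approximations of $G$ is again one. The next two lemmas provide the other
operations that we need.

\begin{lemma}\label{assign}
Let $(\cA,H,h)$ be an approximation of $G\not\cong(\Z,\Z^+)$, and let
$Z\in\cA$. Then there is an approximation $(\cA,H',h')$ with $H\subseteq H'$,
$h'|_H=h$ and $[Z]\in H'$.
\end{lemma}

\begin{proof}
Let $H'$ consist of the elements of $K_0(\cA)$ having a nonzero integer multiple
in $H+\Z[Z]$, torsion elements included. It is finitely generated by (R3), and
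$H'/H$ is free. By (R2) we can assume that the set $\cV$ in (A2) separates $H'$.
Put
\[
C=\{x\in H'\mid d_V(x)\ge0\text{ for all }V\in\cV\},\qquad
\|x\|=\sum_{V\in\cV}d_V(x).
\]

We claim that there is $N\ge1$ such that $h(x)>0$ for all $x\in C\cap H$ with
$\|x\|\ge N$. The monoid $C\cap H$ is generated by the finite torsion subgroup
and finitely many $\cV$-positive elements. By (A2) the latter have multiples
$z_1,\dots,z_r$ with $h(z_k)>0$. There is a finite set $S$ such that each
$x\in C\cap H$ has the form $e+\sum m_kz_k$, with $e\in S$ and $m_k\ge0$. If
$\varepsilon>0$ is below all the $h(z_k)$, then
$h(x)\ge h(e)+(\sum m_k)\varepsilon$. Since $\varepsilon$ is an order-unit and
$\sum m_k$ tends to infinity with $\|x\|$, the claim follows.

Let $y_1,\dots,y_s$ be $\cV$-positive elements which generate $C$ together with
the torsion subgroup. Let $M$ be the monoid generated by $H'\cap K_0(\cA)^+$ and
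$Ny_1,\dots,Ny_s$. It lies between $\langle Ny_1,\dots,Ny_s\rangle$ and $C$, so
it is finitely generated. Its nonzero elements are $\cV$-positive, so
$M\cap(-M)=0$. A nonzero $x\in M\cap H$ is either the class of a nonzero object
or satisfies $\|x\|\ge N$, and in both cases $h(x)>0$.

By Theorem \ref{extension}, $h$ extends to $h'\colon H'\to G$ with $h'(x)>0$ for
all nonzero $x\in M$. This gives (A1). It also gives (A2), because every
$\cV$-positive element of $H'$ has a nonzero multiple in $M$.
\end{proof}

\begin{lemma}\label{glue}
Let $(\cA,H,h)$ be an approximation of $G$. Form $\cA'$ either with no gluing
pair, or with a gluing pair $(X,Y)$ such that $[X],[Y]\in H$ and $h[X]=h[Y]$. Let
$h'$ be the map induced by $h$ on $H'=H/\Z\omega\subseteq K_0(\cA')$. Then
$(\cA',H',h')$ is an approximation of $G$.
\end{lemma}

\begin{proof}
Take $\cV$ as in (A2). Since $h(\omega)=0$, neither $\omega$ nor $-\omega$ is
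$\cV$-positive. So either $\omega$ is torsion, or $d_V(\omega)$ takes both signs
on $\cV$. Thus (B) holds, and $\cA'$ is residually finite by Theorem
\ref{resfinite}. The group $K_0(\cA')/H'\cong(K_0(\cA)/H)\oplus D$ is
torsion-free. Since $\omega\in H$, condition (A1) follows from Theorem
\ref{conservative}.

Let $\cV'$ consist of the balanced members of $\cV$ and of the representations
$V_+^q\oplus V_-^p$, where $V_\pm\in\cV$, $d_{V_+}(\omega)=p>0$ and
$d_{V_-}(\omega)=-q<0$. These are balanced, so we can extend them to $\cA'$. Let
$x\in H$ satisfy $d_V(x)\ge0$ for all $V\in\cV'$. The inequalities
$d_V(x)+t\,d_V(\omega)\ge0$, for $V\in\cV$, then have a common rational solution
$t$, because each of the resulting lower bounds for $t$ is at most each upper
bound. So some $y=mx+m'\omega$, with $m\ge1$, has $d_V(y)\ge0$ for all $V\in\cV$.

If $x$ is $\cV'$-positive, then $y$ is $\cV$-positive, and a multiple of
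$h(y)=mh(x)$ is $>0$. If $x$ is killed by $\cV'$, then $y$ is killed by $\cV$,
since each member of $\cV$ occurs in one of the direct sums forming $\cV'$. In
that case $y$ is torsion, and so is the image of $x$ in $H'$. This proves (A2).
\end{proof}

\begin{theorem}\label{main}
Let $K$ be a countable field. Let $(G,u)$ be a partially ordered abelian group
with order-unit, which is the direct limit of a sequence of finite direct sums of
countable simple Riesz groups and positive homomorphisms. Then there is a
countable unit-regular $K$-algebra $R$ with
$(K_0(R),K_0(R)^+,[R])\cong(G,G^+,u)$.
\end{theorem}

\begin{proof}
Write $G=\varinjlim(G_n,\varphi_n)$, with $G_n=\bigoplus_kG_{n,k}$. By an
approximation of $G_n$ we mean a family of approximations of the summands, where
for a summand $(\Z,\Z^+)$ we always take $(\vect,\Z,\mathrm{id})$. We write
$\cA_n$ for the product of the categories, and $h_n\colon H_n\to G_n$ for the
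direct sum of the homomorphisms. Starting with any approximation of $G_0$, we
construct approximations of all the $G_n$, and exact functors
$\cA_n\to\cA_{n+1}$ which map $H_n$ into $H_{n+1}$ compatibly with $\varphi_n$.

At stage $n$ we are given two objects $X=(X_k)$, $Y=(Y_k)$ of $\cA_n$ and an
element $g=(g_k)\in G_n^+$. In each summand other than $(\Z,\Z^+)$ we proceed as
follows.
\begin{enumerate}
\item If $g_k\ne0$, we take the product with $(\vect,\Z,1\mapsto g_k)$, embedding
the old category as the first factor.
\item By Lemma \ref{assign}, we arrange that $[X_k]$ and $[Y_k]$ have values in
$G_{n,k}$.
\item We apply Lemma \ref{glue}, with gluing pair $(X_k,Y_k)$ if these two values
are equal and nonzero, and with no gluing pair otherwise.
\end{enumerate}
After this, all the short exact sequences of $\cA_n$ have become split, $g$ is the
value of an object, and $X$ and $Y$ have values and are isomorphic if their values
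agree. These statements are automatic in the summands $(\Z,\Z^+)$.

Next we pass to $G_{n+1}$. Let $\varphi_{lk}\colon G_{n,k}\to G_{n+1,l}$ be the
components of $\varphi_n$. By simplicity, each is either zero or strictly
positive. Composition with a nonzero $\varphi_{lk}$ turns an approximation of
$G_{n,k}$ into one of $G_{n+1,l}$. If $G_{n+1,l}$ is not $(\Z,\Z^+)$, we take the
product of the approximations so obtained (the zero category if there are none).
If it is $(\Z,\Z^+)$, then so is every $G_{n,k}$ with $\varphi_{lk}\ne0$, by Lemma
\ref{small}(a), and we use the functor
$(Z_k)\mapsto\bigoplus_kZ_k^{\varphi_{lk}(1)}$ to $\vect$, the sum being over these
$k$.

All the categories and groups are countable. So we can choose the triples
$(X,Y,g)$ in such a way that every triple from every stage, carried forward, is
treated infinitely often. Let $\cA_\infty$ be the direct limit of the categories
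$\cA_n$. It is additive and its idempotents split. For each of its morphisms $f$
there is $f'$ with $ff'f=f$, because the kernel and the image of a morphism of
$\cA_n$ become direct summands in $\cA_{n+1}$.

The maps $h_n$ define a homomorphism $h$ from the monoid of isomorphism classes of
objects of $\cA_\infty$ onto $G^+$. If $h(X)=h(Y)$, then the values of $X$ and $Y$
agree in $G_n$ for all large $n$, so $X$ and $Y$ are made isomorphic at some stage.
Thus $h$ is an isomorphism.

Take an object $U$ with $h(U)=u$, and put $R=\End(U)$. This is a countable regular
$K$-algebra. Its finitely generated projective modules correspond to the direct
summands of the objects $U^m$, and these are all the objects of $\cA_\infty$
because $u$ is an order-unit. Hence $(V(R),[R])\cong(G^+,u)$. In particular $V(R)$
is cancellative, and so $R$ is unit-regular.
\end{proof}

The ideals of a regular ring are generated by idempotents, so a regular ring $R$ is
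simple whenever $V(R)$ is simple. We obtain the Main Theorem, in the following form.

\begin{corollary}\label{simple}
Let $K$ be a countable field. A partially ordered abelian group with order-unit is
isomorphic to $(K_0(R),[R])$ for a countable simple unit-regular $K$-algebra $R$ if
and only if it is a countable simple Riesz group.\qed
\end{corollary}

Recall that a monoid is \emph{separative} if $a+c=b+c$ implies $a=b$ whenever $c$
lies below a multiple of $a$ and below a multiple of $b$.

\begin{corollary}\label{separative}
Let $K$ be a countable field. Every countable simple separative conical refinement
monoid $M$ is isomorphic to $V(R)$ for a simple regular $K$-algebra $R$.
\end{corollary}

\begin{proof}
If $M$ is cancellative, apply Corollary \ref{simple} to its Grothendieck group.
Otherwise, by simplicity and separativity, $a+c=c$ for some $c$ and some $a\ne0$.
Separativity gives $x+a=x$ for all $x\ne0$. Hence every $x$ satisfies $x\le na=a$
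for some $n$, and $M\setminus\{0\}$ is a group with identity $a$. By
\cite[Theorem 8.4 and Corollary 2.2]{AGP}, every countable abelian group with a zero
adjoined is the monoid of a purely infinite simple regular $K$-algebra.
\end{proof}

Finally we record one instance of the perforation that can now be transferred from
ordered groups to rings.

\begin{corollary}\label{perforated}
Over every countable field there is a simple unit-regular algebra $R$ with a unique
rank function, and with finitely generated projective modules $A,B_1,B_2,\dots$,
such that for every $n$ the module $A^n$ embeds in $B_n^2$ but $A$ does not embed in
$B_n$.
\end{corollary}

\begin{proof}
Pardo \cite{Pardo} constructed a torsion-free simple Riesz group $G$ of rank one with
an upward directed hereditary subset $\Delta\subsetneq G^+$ such that
$\Delta+\Delta=G^+$. Realize $G$ by Corollary \ref{simple}. Since $G$ has rank one it
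has a unique state, so $R$ has a unique rank function
\cite[Proposition 17.12]{vnrr}. Take $[A]\in G^+\setminus\Delta$, and for each $n$
take $[B_n]\in\Delta$ with $n[A]\le2[B_n]$. Then $[A]\not\le[B_n]$. The result
follows, since finitely generated submodules of projective $R$-modules are direct
summands.
\end{proof}

\end{document}
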